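\documentclass[reqno,11pt,a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[text={33pc,605pt},centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corro}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\rP}{\mathrm P}
\newcommand{\rE}{\mathrm E}
\newcommand{\ve}{\varepsilon}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\ka}{\kappa}
\newcommand{\me}{\mathrm e}
\newcommand{\md}{\mathrm d}
\newcommand{\mi}{\mathrm i}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fe}{\mathfrak e}
\newcommand{\cD}{\mathcal D}
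\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}

\begin{document}

\title[Sharp depinning asymptotics in two dimensions]{Sharp asymptotics at the depinning transition for two-dimensional Ginzburg-Landau interfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the Ginzburg-Landau $\nabla\phi$ interface model on $\Z^2$ with an even, uniformly convex potential and a $\delta$-pinning of strength $\ve$. We show that, as $\ve\downarrow0$, the exponential decay rate of the two-point function is asymptotic to $(32\pi^2\ka)^{1/4}\ve^{1/2}|\ln\ve|^{-3/4}$, where $\ka$ is the effective conductance of the model. We also find the exact asymptotics of the free energy, expand the height variance up to an error $o(1)$, and identify the near-critical scaling limit as a massive Gaussian free field. The proofs rest on quenched Green kernel asymptotics for the Helffer-Sj\"ostrand random walk.
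\end{abstract}

\maketitle

\section{Introduction}

Let $(\Z^2,E)$ be the square lattice. We write $x\sim y$ for neighbours, $|\cdot|$ for the Euclidean norm, and $B(x,r):=\{y\in\Z^2:|x-y|<r\}$. Every edge carries a fixed orientation, and $\nabla f(e)$ is the increment of $f$ along $e$. For a finite set $U\subset\Z^2$, the \emph{Ginzburg-Landau interface} on $U$ with potential $V$ is the probability measure
\[
\mu_U(\md\phi):=\frac1{Z_U}\exp\Big(-\sum_{e\in E}V(\nabla\phi(e))\Big)\prod_{x\in U}\md\phi(x)\prod_{x\notin U}\delta_0(\md\phi(x)).
\]
The following condition is in force in the whole paper.

\begin{assumption}\label{ass}
$V\in C^2(\R)$ is even, $V(0)=0$, and $c_-\le V''\le c_+$ for some $0<c_-\le c_+<\infty$.
\end{assumption}

In two dimensions this interface is rough: its variance diverges logarithmically with the size of $U$. The \emph{$\delta$-pinned interface} on a finite set $\Lambda$ rewards each contact with height zero by a factor $\ve>0$,
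\[
\mu^\ve_\Lambda(\md\phi):=\frac1{Z^\ve_\Lambda}\exp\Big(-\sum_{e\in E}V(\nabla\phi(e))\Big)\prod_{x\in\Lambda}\big(\md\phi(x)+\ve\delta_0(\md\phi(x))\big)\prod_{x\notin\Lambda}\delta_0(\md\phi(x)).
\]
Let $\mu^\ve$ be any weak accumulation point of $\mu^\ve_\Lambda$ as $\Lambda\uparrow\Z^2$. Let the \emph{free energy} $\mathsf F(\ve)$ be any accumulation point of $|\Lambda|^{-1}\ln(Z^\ve_\Lambda/Z_\Lambda)$ along growing squares. The \emph{mass}, or inverse correlation length, is described by
\[
m^-(\ve):=\liminf_{|x|\to\infty}\frac{-\ln\mu^\ve[\phi(0)\phi(x)]}{|x|},\qquad
m^+(\ve):=\limsup_{|x|\to\infty}\frac{-\ln\mu^\ve[\phi(0)\phi(x)]}{|x|}.
\]

An arbitrarily weak attraction localises the interface. This was shown in \cite{DMRR92} for quadratic $V$ and in \cite{DV00} for uniformly convex $V$, and the positivity of the mass was proved in \cite{IV00}. Thus $\ve=0$ is a critical point. For \emph{Gaussian} interfaces, Bolthausen and Velenik \cite{BV01} showed that the variance is an explicit multiple of $|\ln\ve|$ up to an error $O(\ln|\ln\ve|)$, and that the mass lies between two constant multiples of $\ve^{1/2}|\ln\ve|^{-3/4}$. For general $V$ they estimated the density of pinned sites up to constants. We refer to \cite{Ve06} for a survey. To our knowledge, the critical behaviour of the mass has remained open for non-quadratic $V$, and its exact asymptotics have been unknown even for quadratic $V$.

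We settle this problem for all potentials in Assumption~\ref{ass}. To leading order, the answer depends on $V$ through a single number $\ka\in(0,\infty)$, the effective conductance of the Helffer-Sj\"ostrand random walk (see Theorem~\ref{thm:llt}). For $V(t)=at^2/2$ one has $\ka=a$. Set $\bar g:=1/(2\pi\ka)$ and
\begin{equation}\label{eq:scales}
\sigma^2:=\frac{|\ln\ve|}{4\pi\ka},\qquad
\rho:=\frac{\ve}{\sqrt{2\pi\sigma^2}},\qquad
L:=\Big(\frac{\ka\sigma^2}{\rho}\Big)^{1/2}=\frac{|\ln\ve|^{3/4}}{(32\pi^2\ka)^{1/4}\sqrt\ve}.
\end{equation}
Our first result describes the interface on scales up to $L$. Here $K_0$ is the modified Bessel function of the second kind.

\begin{theorem}\label{thm:local}
As $\ve\downarrow0$, the following hold.
\begin{enumerate}[(i)]
\item Both $\mu^\ve[\phi(0)=0]$ and $\mathsf F(\ve)$ equal $(1+o(1))\,\ve\sqrt{2\ka/|\ln\ve|}$.
\item There is $c_V\in\R$, depending only on $V$, such that
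\[
\mu^\ve[\phi(0)^2]=\frac{1}{4\pi\ka}|\ln\ve|+\frac3{8\pi\ka}\ln|\ln\ve|+c_V+o(1).
\]
\item Locally uniformly in $x\in\R^2\setminus\{0\}$, we have $\mu^\ve[\phi(0)\phi(\lfloor Lx\rfloor)]\to\bar gK_0(|x|)$. For every $f\in C_c(\R^2)$, the law of $L^{-2}\sum_xf(x/L)\phi(x)$ under $\mu^\ve$ converges to the centred Gaussian law with variance $\ka^{-1}\langle f,(1-\Delta)^{-1}f\rangle_{L^2(\R^2)}$.
\end{enumerate}
\end{theorem}

In the definition of the mass, $|x|$ tends to infinity at fixed $\ve$, so Theorem~\ref{thm:local} does not determine it. Our main result says that the two limits can be exchanged.

\begin{theorem}\label{thm:mass}
We have
\[
\lim_{\ve\downarrow0}\frac{|\ln\ve|^{3/4}}{\sqrt\ve}\,m^-(\ve)=\lim_{\ve\downarrow0}\frac{|\ln\ve|^{3/4}}{\sqrt\ve}\,m^+(\ve)=(32\pi^2\ka)^{1/4}.
\]
\end{theorem}

\begin{remark}
(i) \emph{The Gaussian case.} For quadratic $V$, Theorem~\ref{thm:mass} and Theorem~\ref{thm:local}-(ii) sharpen the two-dimensional nearest-neighbour results of \cite{BV01}. For the Gaussian free energy with a square-well attraction, see \cite{La19}.

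(ii) \emph{The constants.} The height at a typical site is nearly Gaussian with variance $\sigma^2$, so pinned sites have density $\rho$. The Helffer-Sj\"ostrand walk is killed at these sites, and each of them has capacity $\sigma^{-2}$. On large scales its generator therefore becomes $\ka\Delta-\rho/\sigma^2=\ka(\Delta-L^{-2})$.

(iii) \emph{Uniformity.} The error terms do not depend on the choice of the accumulation points. We do not claim that $\mu^\ve$ is unique, or that the decay rate in a given direction exists at fixed $\ve$. No modulus of continuity of $V''$ is required.
\end{remark}

The starting point is an idea of Andres, Deuschel and Slowik \cite{ADS20}. In two dimensions, a Green kernel collects equal contributions from all logarithmic time scales. Its leading term is therefore fixed by a local limit theorem, while crude heat kernel bounds suffice at the shortest and longest times. In \cite{ADS20} this gives potential kernel asymptotics and the variance of the unpinned interface. We use it twice in quenched form. At an unpinned site it yields a local central limit theorem for the height, and hence $\rho$. At a pinned site it yields the capacity, although the environment near such a site is strongly distorted.

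Several other ideas are borrowed. The coupling of Langevin dynamics through their noise goes back to \cite{FS97}, and the insertion argument in Lemma~\ref{lem:empty} is of the kind used in \cite{DV00,IV00,BV01}. That many small holes produce a mass term is classical \cite{CM82}; see \cite{MM13} for related asymptotics of Lyapunov exponents. Qualitative local limit theorems for dynamic conductances are in \cite{ACS21,AT21}, quantitative homogenisation for the interface was developed in \cite{AW22,AD24}, and a local central limit theorem for the unpinned height was proved in \cite{Wu22}. We need an estimate that tolerates pinned sites, and we prove it directly. The passage to infinite distances uses an estimate of Agmon type \cite{Ag82}, for a dynamics that is accelerated wherever the pinned set is atypical.

Section~\ref{sec:hk} contains the local limit theorem, and Section~\ref{sec:pins} describes the pinned set. Theorem~\ref{thm:local} is completed in Section~\ref{sec:killed}, and Theorem~\ref{thm:mass} is proved in Section~\ref{sec:mass}. The letters $c,C$ stand for positive constants of varying value that depend only on $V$ and on their subscripts. We write $a\asymp a'$ if $ca\le a'\le Ca$. Further, $\|\cdot\|_p$ is the $L^p$-norm of a random variable and $\|\cdot\|$ is the $\ell^2$-norm.

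\section{Heat kernel asymptotics for the Helffer-Sj\"ostrand walk}\label{sec:hk}

\subsection{Setting and results}
An \emph{environment} is a measurable map $\om:\R\times E\to[c_-,c_+]$. Let $X$ be the walk with generator
\[
\cL^\om_tf(x)=\sum_{y\sim x}\om_t(\{x,y\})\,(f(y)-f(x)).
\]
Its law when started from $x$ at time $s$ is $\rP^\om_{s,x}$, and its kernel is $p^\om_{s,t}(x,y)$. The kernel of the walk killed on leaving $U$ is $p^{\om,U}_{s,t}(x,y)$. The transposed kernels are those of the time-reversed environment. By \cite[Appendix~B]{GOS01} (see also \cite{DD05}), there is $\beta\in(0,\frac12]$ such that, for all environments,
\begin{gather}
p^\om_{s,s+t}(x,y)\le\frac C{1+t}\exp\Big(-\frac{c|x-y|}{\sqrt{1+t}}\Big),\label{eq:GB}\\
\sum_y\big|p^\om_{s,s+t}(x,y)-p^\om_{s,s+t}(x',y)\big|\le C\Big(\frac{|x-x'|}{\sqrt t}\Big)^{2\beta}.\label{eq:Nash}
\end{gather}
The strong Markov property and the Chapman-Kolmogorov equation then give
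\begin{gather}
\rP^\om_{s,x}\Big[\sup_{u\le t}|X_{s+u}-x|\ge r\Big]\le C\me^{-cr/\sqrt{1+t}},\label{eq:exit}\\
\big|p^\om_{s,s+t}(x,y)-p^\om_{s,s+t}(x,y')\big|\le\frac Ct\Big(\frac{|y-y'|}{\sqrt t}\Big)^{2\beta}.\label{eq:hoelder}
\end{gather}
Suppose that $\partial_tu=\cL^\om_tu$ on $[t-R,t]\times B(x,R)$. Representing $u_t$ by the reversed walk and using \eqref{eq:Nash} and \eqref{eq:exit}, we get
\begin{equation}\label{eq:interior}
|u_t(x)-u_t(x')|\le C(1+R)^{-\beta}\sup_{[t-R,t]\times B(x,R+1)}|u|,\qquad x'\sim x.
\end{equation}
Finally, splitting a loop at its midpoint shows that
\begin{equation}\label{eq:loop}
0\le p^\om_{0,t}(x,x)-p^{\om,U}_{0,t}(x,x)\le C(1+t)^{-1}(\pi+\pi').
\end{equation}
Here $\pi$ is the probability that the walk from $(0,x)$ leaves $U$ within time $t/2$, and $\pi'$ is the same probability for the reversed walk from $(t,x)$.

Now let $U$ be finite, and let $d(x)$ be the distance from $x$ to $U^c$. For $x\in U$, the density of $\phi(x)$ at zero under $\mu_U$ is $\ff_U(x):=Z_{U\setminus\{x\}}/Z_U$. The law of $\phi(x)$ is even and log-concave, so $\ff_U(x)^{-2}$ is comparable to its variance. By the Brascamp-Lieb inequality \cite{BL76} and the Cram\'er-Rao bound, the variance is comparable to the effective resistance between $x$ and $U^c$. Hence
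\begin{equation}\label{eq:BL}
\mu_U[\phi(x)^2]\asymp\ff_U(x)^{-2}\asymp\ln(1+d(x)),\qquad \mu_U[\me^{a\phi(x)}]\le\me^{Ca^2\ln(1+d(x))}.
\end{equation}

Let $(W(x))_{x\in\Z^2}$ be independent two-sided Brownian motions, and let $M:\Z^2\to[1,\infty)$ be a \emph{mobility}. We denote by $(\phi_t)_{t\in\R}$ the stationary solution of
\begin{equation}\label{eq:SDE}
\md\phi_t(x)=M_x\sum_{y\sim x}V'(\phi_t(y)-\phi_t(x))\,\md t+\sqrt{2M_x}\,\md W_t(x),\qquad x\in U,
\end{equation}
with $\phi_t=0$ off $U$, and by $\E$ the expectation over $W$. This process is reversible for $\mu_U$, with Dirichlet form $\cD(F,G)=\sum_{y\in U}M_y\,\mu_U[\partial_yF\,\partial_yG]$. From now on
\[
\om_t(e):=V''(\nabla\phi_t(e)).
\]
The walk $X$ always has generator $\cL^\om_t$, whatever $M$ is.

We recall the Helffer-Sj\"ostrand representation \cite{HS94,NS97,GOS01}. For families $u=(u_x)_{x\in U}$ and $v=(v_x)_{x\in U}$ in $H^1(\mu_U)$, extended by zero off $U$, let
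\[
\cE(u,v):=\sum_{x\in U}M_x^{-1}\cD(u_x,v_x)+\sum_{e\in E}\mu_U\big[V''(\nabla\phi(e))\nabla u(e)\nabla v(e)\big].
\]
If $0\in U$, then the unique solution $u$ of the first equation below satisfies the second:
\begin{equation}\label{eq:HS1}
\cE(u,v)=\mu_U[v_0]\ \text{ for all }v,\qquad\quad\mu_U[\phi(0)\phi(x)]=\mu_U[u_x].
\end{equation}
For general $M$ this is the usual statement in the variables $\phi(x)/\sqrt{M_x}$.

For $M\equiv1$, let $\cH$ be the self-adjoint operator of $\cE$. Then $-\cH$ generates the pair $(X_t,\phi_t)$, killed when $X$ leaves $U$. For $\Phi=\sum_xh(x)\phi_0(x)$ and Lipschitz $F$,
\begin{equation}\label{eq:HS2}
\E[\Phi F(\Phi)]=\E[\Gamma_hF'(\Phi)],\qquad \Gamma_h:=\int_0^\infty\sum_{y,z}h(y)\,p^{\om,U}_{0,t}(y,z)\,h(z)\,\md t.
\end{equation}
In particular $\mu_U[\phi(y)\phi(z)]=\int_0^\infty\E p^{\om,U}_{0,t}(y,z)\,\md t$. Stein's lemma \cite[Chapter~3]{NP12} turns \eqref{eq:HS2} into
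\begin{equation}\label{eq:Stein}
d_{\mathrm{TV}}\big(\Phi,\mathrm N(0,a^2)\big)\le2a^{-2}\,\E|\Gamma_h-a^2|,\qquad a>0.
\end{equation}

In this section $L\ge2$ is a free parameter. A set is \emph{admissible} if $M=1$ and $d\le L^3$ on it. We write $\bar p_t$ for the kernel of the walk with constant conductances $\ka$.

\begin{theorem}\label{thm:llt}
There are $\ka,\gamma>0$, depending only on $V$, with the following property. Let $\delta\in(0,\frac12]$, $q<\infty$ and $\sqrt L\le r\le L^2$. Let $D=B(y,r)$ be admissible, with $|D\setminus U|\le(\ln L)^2$. Let $1\le t\le r^2$, and suppose that $t\ge L^\delta$ or $B(y,\sqrt L)\subset U$. Then, for each $s$, with probability at least $1-C_{\delta,q}t^{-q}$,
\begin{equation}\label{eq:llt}
\sup_z\big|p^\om_{s,s+t}(y,z)-\bar p_t(y,z)\big|\le\frac Ct\big(t^{-\gamma}+\me^{-cr/\sqrt t}\big).
\end{equation}
\end{theorem}

By \eqref{eq:GB}, the same bound holds in expectation, with a constant $C_\delta$.

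\subsection{Proof of Theorem~\ref{thm:llt}}
We first show that the environment is almost a local function of the noise. Let $B(e,R)$ be the ball around the midpoint of the edge $e$. Let $\phi^{e,R,s}$ solve \eqref{eq:SDE} on $B(e,R)$, with unit mobility and the same $W$, starting from zero at time $s$.

\begin{lemma}\label{lem:loc}
Let $a>0$ and $r\ge L^a$, and let $B(e,r)\subset U$ be admissible. Let $4\le R\le r$ and $0\le t-s\le R$, and let $e'$ share an endpoint with $e$. Then, for all $p<\infty$,
\[
\big\|\nabla\phi_t(e')-\nabla\phi^{e,R,s}_t(e')\big\|_p\le C_{p,a}(1+t-s)^{-\beta/2}\ln R.
\]
In particular $\|\nabla\phi_t(e')\|_p\le C_{p,a}$.
\end{lemma}

\begin{proof}
The difference of two solutions with unit mobility solves $\partial_tu=\cL^{\om'}_tu$ on their common domain. Here $\om'$ is a difference quotient of $V'$, and so it is an environment.

We begin with height bounds. By the maximum principle, $\phi^{e,R,s}$ differs from the stationary solution on $B(e,R)$ by at most the maximal modulus of the latter at time $s$. By \eqref{eq:BL} and \eqref{eq:SDE}, the supremum of $|\phi^{e,R,s}(x)|$ over a unit time interval therefore has $L^p$-norm at most $C_p\ln R$. For $\phi(x)$ with $x\in B(e,r)$, the corresponding bound is $C_p\ln L\le C_{p,a}\ln r$. As these bounds hold for all $p$, a maximum over $N$ such variables costs only a factor $C_{p,\eta}N^\eta$, for any $\eta>0$.

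Let $R_j=2^jR$ for $0\le j\le J$, where $R_J\in(r/2,r]$. Put $\phi^j=\phi^{e,R_j,t-R_j}$ and $\phi^{J+1}=\phi$. By \eqref{eq:interior} with radius $R_j/2$,
\[
\|\nabla\phi^{j+1}_t(e')-\nabla\phi^j_t(e')\|_p\le C_{p,a}R_j^{-\beta/2}.
\]
In the same way, \eqref{eq:interior} with radius $(t-s)/2$ bounds $\|\nabla\phi^0_t(e')-\nabla\phi_t^{e,R,s}(e')\|_p$ by $C_p(1+t-s)^{-\beta/2}\ln R$. Summing gives the estimate. For the last claim take $R=4$ and $s=t$.
\end{proof}

Given a large parameter $S$, we write $Y\prec A$, or $Y=O_\prec(A)$, if $\|Y\|_p\le C_{p,\eta,a}S^\eta A$ for all $p<\infty$ and $\eta>0$. Such bounds are preserved by averages and by maxima of polynomially many terms. Put $\theta:=\beta/40$.

\begin{lemma}\label{lem:char}
There is $\ka\in(0,\infty)$ with the following property. Let $R=\sqrt S(\ln S)^2$ and $r\ge\max(L^a,2R)$, and let $B(y,2r)\subset U$ be admissible. Then, for $S|\xi|^2\le1$,
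\[
\rE^\om_{s,y}\big[\me^{\mi\xi\cdot(X_{s+S}-y)}\big]-\me^{-\ka S|\xi|^2}\prec S^{-\theta}.
\]
\end{lemma}

\begin{proof}
We may take $s=0$. Fix an integer $\tau\in[S^{1/10},2S^{1/10}]$, and put $s_0=\lceil S^{1-2\theta}\rceil$ and $n=\lfloor(S-s_0)/\tau\rfloor-1$. For $0\le j<\tau$ let $s_j=s_0+j$ and $t_j=s_j+n\tau$, so that $S-2\tau\le t_j\le S$. Define
\[
\om^j_t(e):=V''\big(\nabla\phi_t^{e,\tau,s_j+k\tau}(e)\big),\qquad s_j+k\tau\le t<s_j+(k+1)\tau.
\]
The restrictions of $\om^j$ to these time slots are i.i.d. Their law is invariant under the symmetries of $\Z^2$, and their range of dependence is at most $2\tau$. The annealed displacement of the $\om^j$-walk during one slot is thus centred, with covariance matrix of the form $2\ka_\tau\tau\,\mathrm{Id}$. By \eqref{eq:GB}, $c\le\ka_\tau\le C$ for large $\tau$.

\smallskip
\emph{Step 1.} We claim that, for all $j$ and $z$,
\begin{equation}\label{eq:slots}
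\rE^{\om^j}_{s_j,z}\big[\me^{\mi\xi\cdot(X_{t_j}-z)}\big]-\me^{-\ka_\tau S|\xi|^2}\prec S^{-\theta}.
\end{equation}
Take $z=0$. Let $Y_{k,x}$ be the quenched characteristic function at $\xi$ of the displacement during slot $k$, starting from $x$. Let $\mathsf q=\E Y_{k,x}$, and let $\pi_k$ be the quenched law of the walk after $k$ slots. The expectation in \eqref{eq:slots} equals
\[
\mathsf q^n+\sum_{k<n}\mathsf q^{n-k-1}\Delta_k,\qquad\Delta_k:=\sum_x\pi_k(x)\,\me^{\mi\xi\cdot x}(Y_{k,x}-\mathsf q).
\]
By Taylor expansion and \eqref{eq:GB}, $\mathsf q=\me^{-\ka_\tau\tau|\xi|^2}+O((\tau/S)^{3/2})$. Hence $\mathsf q^n=\me^{-\ka_\tau S|\xi|^2}+O(S^{-\theta})$.

The $\Delta_k$ are martingale differences. In the expectation defining $Y_{k,x}-1$, discard the paths that leave $B(x,\tau)$. By \eqref{eq:exit} the error is at most $C\me^{-c\sqrt\tau}$. The resulting variables are bounded by $C\sqrt{\tau/S}$, are independent of $\pi_k$, and split into $C\tau^2$ families of independent variables. Since $\|\pi_k\|^2\le C/(1+k)$, Hoeffding's inequality gives
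\[
\|\Delta_k\|_p\le C_p\tau^{5/2}S^{-1/2}(1+k)^{-1/2}+C\me^{-c\sqrt\tau}.
\]
By Burkholder's inequality the sum over $k$ is $O_\prec(S^{-1/4})$. This proves \eqref{eq:slots}.

\smallskip
\emph{Step 2.} We compare $\om$ with $\om^j$ after integration in time. Let $e$ meet $B(y,R)$, let $m\in[s_j,t_j)$ be an integer, and write $m=s_j+k\tau+i$ with $0\le i=i(j,m)<\tau$. On $[m,m+1]$, the processes $\zeta=\nabla\phi(e)$ and $\tilde\zeta=\nabla\phi^{e,\tau,s_j+k\tau}(e)$ have the same martingale part $N$, with $\md\langle N\rangle=4\,\md t$. Their drifts $w$ and $\tilde w$ are signed sums of $V'$ over the gradients adjacent to $e$. It\^o's formula gives
\begin{align*}
2\int_m^t(\om_u-\om^j_u)(e)\,\md u={}&\big[V(\zeta)-V(\tilde\zeta)\big]_m^t-\int_m^t\big(V'(\zeta)w-V'(\tilde\zeta)\tilde w\big)\,\md u\\
&-\int_m^t\big(V'(\zeta)-V'(\tilde\zeta)\big)\,\md N.
\end{align*}
Recall that $V'$ is Lipschitz and $V'(0)=0$. By Lemma~\ref{lem:loc} and the inequalities of H\"older and Burkholder, the right-hand side is $O_\prec((1+i)^{-\beta/2})$. The left-hand side is Lipschitz in $t$, so a grid of mesh $1/S$ yields
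\begin{equation}\label{eq:Xi}
\Xi:=\max_{j,m,e}\ \sup_{t\in[m,m+1]}(1+i(j,m))^{\beta/2}\Big|\int_m^t(\om_u-\om^j_u)(e)\,\md u\Big|\prec1.
\end{equation}

\smallskip
\emph{Step 3.} Let $B=B(y,R)$, and put
\[
f_t(z)=p^{\om,B}_{0,t}(y,z),\qquad g^j_t(z)=\sum_xp^{\om^j,B}_{t,t_j}(z,x)\,\me^{\mi\xi\cdot(x-y)}.
\]
By \eqref{eq:GB}, \eqref{eq:exit} and \eqref{eq:slots},
\[
\langle f_{t_j},g^j_{t_j}\rangle=\rE^\om_{0,y}\big[\me^{\mi\xi\cdot(X_S-y)}\big]+O(S^{-\theta}),\qquad
\langle f_{s_j},g^j_{s_j}\rangle=\me^{-\ka_\tau S|\xi|^2}+O_\prec(S^{-\theta}).
\]
The difference of the two brackets is
\[
I_j=-\int_{s_j}^{t_j}\sum_e(\om_t-\om^j_t)(e)\,\nabla f_t(e)\,\nabla g^j_t(e)\,\md t.
\]
As the conductances are bounded, $\|\partial_t\nabla f_t\|\le C\|\nabla f_t\|$. In particular $\|\nabla f_t\|$ changes by at most a constant factor on a unit interval. The same is true for $g^j$. Integrating by parts on each $[m,m+1]$, we obtain
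\[
|I_j|\le C\,\Xi\sum_m(1+i(j,m))^{-\beta/2}\Big(\int_m^{m+1}\|\nabla f_t\|^2\md t\Big)^{1/2}\Big(\int_m^{m+1}\|\nabla g^j_t\|^2\md t\Big)^{1/2}.
\]
The energy inequality gives $\int_{s_0}^\infty\|\nabla f_t\|^2\md t\le C/s_0$ and $\int_{s_j}^{t_j}\|\nabla g^j_t\|^2\md t\le CR^2$. Moreover $f$ does not depend on $j$, and for fixed $m$ the average of $(1+i(j,m))^{-\beta}$ over $j$ is at most $C\tau^{-\beta}$. By the Cauchy-Schwarz inequality and \eqref{eq:Xi},
\[
\frac1\tau\sum_j|I_j|\le C\,\Xi\,\tau^{-\beta/2}s_0^{-1/2}R\prec S^{\theta-\beta/20}=S^{-\theta}.
\]
This proves the lemma with $\ka_\tau$ in place of $\ka$.

\smallskip
\emph{Step 4.} Let $\tau\le\tau'\le2\tau$. Apply the estimate just proved to both $\tau$ and $\tau'$, with $L=S=\tau^{10}$, $a=\frac12$, $U=B(y,L)$, $M\equiv1$ and $S|\xi|^2=1$. It gives $|\ka_\tau-\ka_{\tau'}|\le C_\eta\tau^{\eta-10\theta}$. Hence $\ka_\tau$ converges to some $\ka\in[c,C]$, and $\ka_\tau-\ka\prec S^{-\theta}$.
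\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:llt}]
We may assume that $s=0$ and that $t$ is large. If $t<L^\delta$, we replace $r$ by $\sqrt L$, so that $D\subset U$. This is harmless, because the new exponential term is at most $\me^{-c\sqrt t}$. Let $n=\lceil t^{\theta/4}\rceil$, $S=t/n$, $a=\delta/4$ and $r'=\max(L^a,2R)$, with $R$ as in Lemma~\ref{lem:char}.

Fix $\xi$ with $|\xi|\sqrt t\le n^{1/8}$. Let $Y_i(z)$ be the quenched characteristic function of the displacement during $[iS,(i+1)S]$, starting from $z\in B(y,r/2)$. Lemma~\ref{lem:char} applies to $Y_i(z)$ unless $z$ lies within distance $2r'$ of $D\setminus U$. At such exceptional points we use
\[
|Y_i(z)-\me^{-\ka S|\xi|^2}|\le C|\xi|\sqrt S\le Cn^{-3/8}.
\]
They exist only if $t\ge L^\delta$, and then their number is $O_\prec(S)$. By \eqref{eq:GB}, $X_{iS}$ is exceptional with probability $O_\prec(1/(1+i))$. We telescope over $i<n$, stop when $X_{iS}$ leaves $B(y,r/2)$, and use $nS^{-\theta}\le C/n$. This gives
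\[
\big|\rE^\om_{0,y}\big[\me^{\mi\xi\cdot(X_t-y)}\big]-\me^{-\ka t|\xi|^2}\big|\le C\me^{-c_1r/\sqrt t}+O_\prec(n^{-3/8})
\]
for some $c_1>0$. The Gaussian here differs from the characteristic function of $\bar p_t$ by at most $Ct|\xi|^4$, which is negligible.

Put $J=\min(n^{1/8},\me^{c_1r/(4\sqrt t)})$ and $f=p^\om_{0,t}(y,\cdot)-\bar p_t(y,\cdot)$. By \eqref{eq:hoelder}, convolution with $\bar p_{t/J}$ changes $f$ by at most $Ct^{-1}J^{-\beta}$. The characteristic function of $\bar p_{t/J}$ is at most $\me^{-ct|\xi|^2/J}$ on $[-\pi,\pi]^2$. Splitting the Fourier inversion integral at $|\xi|\sqrt t=J$, we get
\[
t\sup|f|\le CJ^{-\beta}+CJ\me^{-cJ}+CJ^2\me^{-c_1r/\sqrt t}+O_\prec(n^{-1/8}).
\]
Markov's inequality now gives \eqref{eq:llt}.
\end{proof}

\subsection{Short and long times}
Two further estimates cover the time ranges in which Theorem~\ref{thm:llt} is not precise enough. In both, $M\equiv1$.

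\begin{lemma}\label{lem:short}
For each $t\ge0$, $\E p^\om_{0,t}(x,x)$ converges as $L\to\infty$ to a limit $j(t)$. The convergence is uniform over all $U$ and $x$ for which $B(x,\sqrt L)\subset U$ is admissible.
\end{lemma}

\begin{proof}
The environment $\om^R_u(e):=V''(\nabla\phi^{e,R,u-R}_u(e))$ has a translation invariant law that does not depend on $U$. By Lemma~\ref{lem:loc} and the continuity of $V''$, we have $\E|\om_u(e)-\om^R_u(e)|\to0$ as $L\to\infty$ and then $R\to\infty$. This holds uniformly in $u$ and in $e\subset B(x,\sqrt L/2)$. Duhamel's formula and \eqref{eq:GB} show that $\E|p^\om_{0,t}(x,x)-p^{\om^R}_{0,t}(x,x)|\to0$ in the same iterated limit. The claim follows from the Cauchy criterion.
\end{proof}

\begin{lemma}\label{lem:tail}
Let $Q\ni x$ be a square of side $r$. Suppose that $r^{-2}\sum_Qf^2\le\Theta\|\nabla f\|^2$ for all $f$ vanishing off $U$. Then, for $T\ge1$,
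\[
\int_{2T}^\infty\E p^{\om,U}_{0,t}(x,x)\,\md t\le C\big(1+\Theta+\ln^2(r/\sqrt T)\big)\sum_z\E p^{\om,U}_{0,T/2}(x,z).
\]
\end{lemma}

\begin{proof}
The integral equals $\langle v,\cH^{-1}v\rangle$, where $v=\me^{-T\cH}\delta_x$, that is, $v_y(\phi_0)=\E[p^{\om,U}_{0,T}(y,x)\,|\,\phi_0]$. Since $\cE(u,u)\ge c_-\mu_U[\|\nabla u\|^2]$, it is at most
\[
C\,\E\sup_f\frac{\langle v(\phi_0),f\rangle^2}{\|\nabla f\|^2},
\]
the supremum being over $f$ vanishing off $U$. Let $\pi=\sum_z\E[p^{\om,U}_{T/2,T}(z,x)\,|\,\phi_0]$. By self-adjointness, $\E\pi$ is the last sum in the statement. We have $v_y\le C\pi/T$, and the geometric mean of this bound and \eqref{eq:GB} is
\[
v_y\le C\sqrt\pi\,T^{-1}\me^{-c|y-x|/\sqrt T}.
\]
By the planar Poincar\'e inequality, the averages of $|f|$ over two adjacent or overlapping squares of comparable size differ by at most $C\|\nabla f\|$. So the average of $|f|$ over a square of side $\lceil\sqrt T\rceil$ at distance $k\sqrt T$ from $x$ is at most $C(1+k+\sqrt\Theta+|\ln(r/\sqrt T)|)\|\nabla f\|$. Summing over a tiling by such squares finishes the proof.
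\end{proof}

\section{The set of pinned sites}\label{sec:pins}

Expanding the product in the definition of $\mu^\ve_\Lambda$ gives
\[
\mu^\ve_\Lambda=\sum_{A\subset\Lambda}\nu(A)\,\mu_{\Lambda\setminus A},\qquad\nu(A):=\ve^{|A|}Z_{\Lambda\setminus A}/Z^\ve_\Lambda.
\]
We call the points of $A$ \emph{pins} and always write $U=\Lambda\setminus A$. Note that
\begin{equation}\label{eq:pap}
\nu(A\cup\{x\})=\ve\,\ff_U(x)\,\nu(A),\qquad x\in U.
\end{equation}
By \eqref{eq:BL}, $\nu$ and its conditional laws are dominated by Bernoulli percolation with parameter $C\ve$.

From now on $\ve$ is small and $L$ is given by \eqref{eq:scales}. Set
\[
\la:=\ln L,\qquad r_0:=L\la^{-2},\qquad b:=\lfloor L\la^{-1/10}\rfloor,\qquad\ell:=L\sqrt{\ln\la}.
\]
Then $\sigma^2=\bar g\la+O(\ln\la)$, $\rho L^2\asymp\la$, $\ve L^2\asymp\la^{3/2}$ and $\rho b^2\asymp\la^{4/5}$.

We tile $\Z^2$ by \emph{blocks}, which are squares of side $b$. A block $Q$ is \emph{empty} if $Q\subset U$. It is \emph{regular} if
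\begin{equation}\label{eq:regular}
\sum_{x\in Q}f(x)^2\le C_0L^2\sum_{e\subset Q}\nabla f(e)^2\qquad\text{for all $f$ vanishing on $Q\setminus U$},
\end{equation}
where $C_0$ will be fixed in Lemma~\ref{lem:good}. It is \emph{good} if $Q\subset\Lambda$ and
\begin{itemize}
\item $Q$ is regular;
\item $\big||A\cap Q|-\rho b^2\big|\le\la^{-1/10}\rho b^2$;
\item the pins in $Q$ are at distance at least $r_0$ from each other and from $Q^c$.
\end{itemize}
Otherwise it is \emph{bad}. A site $x$ is \emph{deep} if all blocks meeting $B(x,\ell)$ are good. Finally, $\cR_x$ is the event that the block of $x$ is regular and $d(x)\ge r_0$.

\subsection{The height at a typical site}
Here is the first use of the logarithmic Green kernel asymptotics.

\begin{lemma}\label{lem:site}
On $\cR_x$ we have
\[
\big|\mu_U[\phi(x)^2]-\sigma^2\big|\le C\la^{1/5},\qquad|\ve\ff_U(x)-\rho|\le C\la^{-1/2}\rho.
\]
\end{lemma}

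\begin{proof}
Take $M\equiv1$ and let $\Gamma=\int_0^\infty p^{\om,U}_{0,t}(x,x)\,\md t$. A regular block is not empty, so $B(x,r_0)\subset U$ is admissible. Theorem~\ref{thm:llt}, \eqref{eq:loop} and \eqref{eq:exit} give
\[
\int_0^{r_0^2}\E\big|p^{\om,U}_{0,t}(x,x)-\bar p_t(x,x)\big|\,\md t\le C.
\]
Also $\int_0^{r_0^2}\bar p_t(x,x)\,\md t=\sigma^2+O(\ln\la)$. Lemma~\ref{lem:tail}, applied to the block of $x$ with $\Theta=C_0L^2/b^2$, gives
\begin{equation}\label{eq:tailR}
\int_{r_0^2}^\infty\E p^{\om,U}_{0,t}(x,x)\,\md t\le C\la^{1/5}.
\end{equation}
Thus $\E|\Gamma-\sigma^2|\le C\la^{1/5}$, which proves the first claim.

By \eqref{eq:Stein}, the law of $\phi(x)/\sigma$ is within $C\la^{-4/5}$ of $\mathrm N(0,1)$ in total variation. Its density $f$ is even and log-concave. Let $a=\la^{-1/4}$. The averages $f_1$ and $f_2$ of $f$ over $[0,a]$ and $[2a,3a]$ both equal $(2\pi)^{-1/2}+O(\la^{-1/2})$, and
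\[
f_1\le f(0)\le f(a)^2/f(2a)\le f_1^2/f_2.
\]
Since $\ff_U(x)=f(0)/\sigma$, the second claim follows.
\end{proof}

\subsection{Bad blocks are rare}

\begin{lemma}\label{lem:empty}
For every finite family $\cS$ of blocks,
\[
\nu[\text{all blocks of $\cS$ are empty}]\le(C\la^{-4/5})^{|\cS|}.
\]
\end{lemma}

\begin{proof}
On this event, let $\cS^*$ be the union of the connected components of empty blocks that meet $\cS$. Its blocks can be ordered so that each is adjacent to a non-empty block or to an earlier one. In this order, insert one pin anywhere in each block. By \eqref{eq:pap} and \eqref{eq:BL}, every insertion multiplies the weight by at least $c\ve/\sqrt\la\ge c\rho$. Given $\cS^*$, the resulting set determines both $A$ and the inserted pins. Hence $\nu[\cS^*=\cS']\le(c\rho b^2)^{-|\cS'|}$. There are at most $C^k$ possible families $\cS'$ of size $k$, and we sum over $k\ge|\cS|$.
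\end{proof}

In particular, uniformly in $\Lambda$ and $x$,
\begin{equation}\label{eq:dtail}
\nu[d(x)\ge kb]\le C\me^{-ck^2}.
\end{equation}
By \eqref{eq:BL}, the heights have moments of all orders bounded uniformly in $\Lambda$, and $\mu^\ve_\Lambda[0<|\phi(x)|\le a]\le Ca$. So accumulation points $\mu^\ve$ exist, and covariances and the probability of $\{\phi(0)=0\}$ pass to the limit. It is therefore enough to prove our estimates uniformly over $\Lambda$ containing a large ball, whose radius may depend on $\ve$ and on the sites considered.

\begin{lemma}\label{lem:good}
Let $Q\subset\Lambda$ be a block. Condition on a configuration of $A\setminus Q$ for which one of the four neighbours of $Q$ is not empty. If $C_0$ is large enough, then $Q$ is regular with probability at least $1-\me^{-c\la^{4/5}}$, and good with probability at least $1-C\la^{-1/2}$.
\end{lemma}

\begin{proof}
In this proof $\nu$ denotes the conditional law, and $\bar N:=\rho b^2$.

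\smallskip
\emph{Step 1.} Place $c\bar N$ squares of side $\lceil\rho^{-1/2}\rceil$ in $Q$, at mutual distance at least $\rho^{-1/2}$. We have $\ve\ff_U\ge c\rho$ on $Q\cap U$. By \eqref{eq:pap}, each square contains a pin with probability at least $c$, whatever happens outside it. So with probability at least $1-\me^{-c\bar N}$, the block contains $c\bar N$ pins at mutual distance at least $\rho^{-1/2}$. Let $\pi$ be the uniform law on them.

The mean-zero Neumann Green function of the square satisfies the standard bound $G(y,z)\le C\ln(4b/(1+|y-z|))$. Thus
\[
\langle\pi,G\pi\rangle\le C(\la/\bar N+\ln\la)\le C\la^{1/5}.
\]
If $f$ vanishes at the pins, its mean $\bar f$ over $Q$ satisfies
\[
\bar f^{\,2}=(\bar f-\pi[f])^2\le\langle\pi,G\pi\rangle\sum_{e\subset Q}\nabla f(e)^2.
\]
Together with the Poincar\'e inequality this gives \eqref{eq:regular}.

\smallskip
\emph{Step 2.} By Bernoulli domination, the separation condition fails with probability at most $C\ve^2b^2r_0^2+C\ve br_0\le C\la^{-1/2}$.

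\smallskip
\emph{Step 3.} Let $N=|A\cap Q|$ and $I=\sum_{x\in Q\cap U}\ve\ff_U(x)$. By \eqref{eq:pap}, $\nu[NF(N)]=\nu[IF(N+1)]$ for every $F$. The choice $F(k)=k-\bar N$ gives $\nu[(N-I)(N-\bar N)]=\nu[I]$, and therefore
\[
\nu[(N-\bar N)^2]\le2\nu[I]+\nu[(I-\bar N)^2].
\]
At most $C(Nr_0^2+br_0)$ sites of $Q$ have $d<r_0$. If $Q$ is regular, Lemma~\ref{lem:site} applies to all other sites, so
\[
|I-\bar N|\le C\la^{-1/2}\bar N+C\la^{-5/2}N+C.
\]
In any case $I\le C\la^{3/2}$, and $\nu[N^2]\le C\la^3$. With Step 1 we get $\nu[(N-\bar N)^2]\le C\bar N$. By Chebyshev's inequality, the counting condition fails with probability at most $C\la^{1/5}/\bar N\le C\la^{-3/5}$.
\end{proof}

\begin{corro}\label{cor:peierls}
For every family $\cS$ of blocks in $\Lambda$,
\begin{equation}\label{eq:peierls}
\nu[\text{all blocks of $\cS$ are bad}]\le(C\la^{-1/2})^{\lceil|\cS|/2\rceil}.
\end{equation}
If $B(x,2\ell)\subset\Lambda$, then
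\begin{equation}\label{eq:deep}
\nu[\cR_x^c]\le C\la^{-5/2},\qquad\nu[x\text{ is not deep}]\le C\la^{-3/10}\ln\la.
\end{equation}
\end{corro}

\begin{proof}
Choose $\cS'\subset\cS$ of size $\lceil|\cS|/2\rceil$ whose blocks lie in columns of the same parity. Decompose according to the set $\cS_1\subset\cS'$ of blocks whose right neighbour is empty. Apply Lemma~\ref{lem:good} successively to the blocks of $\cS'\setminus\cS_1$, and then Lemma~\ref{lem:empty} to the right neighbours of $\cS_1$. Summing over $\cS_1$ gives $(C\la^{-1/2}+C\la^{-4/5})^{|\cS'|}$, which proves \eqref{eq:peierls}.

The second bound in \eqref{eq:deep} is a union bound over $C\la^{1/5}\ln\la$ blocks. For the first, note that $\nu[d(x)<r_0]\le C\ve r_0^2\le C\la^{-5/2}$. All four neighbours of the block of $x$ are empty with probability at most $C\la^{-16/5}$, and otherwise Lemma~\ref{lem:good} applies.
\end{proof}

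\begin{proof}[Proof of Theorem~\ref{thm:local}-(i)]
Let $B(x,2\ell)\subset\Lambda$. By \eqref{eq:pap}, Lemma~\ref{lem:site} and \eqref{eq:deep},
\[
\nu[x\in A]=\nu\big[\ve\ff_U(x);\,x\in U\big]=\rho\,(1+O(\la^{-1/2}))+O(\ve\la^{-5/2}).
\]
This is $(1+o(1))\rho$, and $\rho=\ve\sqrt{2\ka/|\ln\ve|}$. Next, $\partial_\ve\ln Z^\ve_\Lambda=\ve^{-1}\nu[|A|]\le C|\Lambda|$. Fatou's lemma, applied in both directions, gives
\[
\mathsf F(\ve)=(1+o(1))\int_0^\ve\sqrt{2\ka/|\ln u|}\,\md u=(1+o(1))\rho.\qedhere
\]
\end{proof}

\section{Green kernel asymptotics among the pinned sites}\label{sec:killed}

\subsection{The killed walk}
Near a deep site, the pins act like killing at a constant rate. Put
\[
k_t(y,z):=\me^{-\ka t/L^2}\,\bar p_t(y,z).
\]
The error terms $o(\cdot)$ below are deterministic, and uniform in $\Lambda$, $A$, $M$ and the indicated variables.

\begin{prop}\label{prop:killed}
Fix $K\ge1$. Let $x_0$ be deep, and let $M=1$ on $B(x_0,\ell)$. With probability at least $1-L^{-10}$, the following hold for all $y,z\in B(x_0,KL)$.
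\begin{enumerate}[(i)]
\item For $t\in[L^2/K,KL^2]$ we have $p^{\om,U}_{0,t}(y,z)\le k_t(y,z)+o(L^{-2})$. If in addition $d(y),d(z)\ge r_0$, then $p^{\om,U}_{0,t}(y,z)=k_t(y,z)+o(L^{-2})$.
\item If $d(y)\ge r_0$ and $t\le L^2$, then
\[
p^\om_{0,t}(y,y)-p^{\om,U}_{0,t}(y,y)\le C(1+t)^{-1}\big(tL^{-2}+\la^{-1/6}\big).
\]
\end{enumerate}
\end{prop}

\begin{proof}
Let $D=B(x_0,\ell/2)$ and $A'=A\cap D$. The ball $B(x_0,\ell)$ contains at most $C\la\ln\la$ pins, so Theorem~\ref{thm:llt} applies at each $y\in D$ with $r=\ell/2$. The kernels are Lipschitz in time. A union bound over a polynomial grid therefore shows that, for fixed $\delta$ and small $\ve$, with probability at least $1-L^{-10}$, the estimate \eqref{eq:llt} holds for all
\[
y\in D,\qquad|s|\le L^3,\qquad L^\delta\le t\le\ell^2/4.
\]
This remains true if $\delta=\delta(\ve)$ tends to zero slowly enough. We work on this event. All times below are $O(L^2)$.

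\smallskip
\emph{Step 1.} We compute the Green kernel at a pin by the splitting of \cite{ADS20}. For $z\in A'$ and $T\in[L^2/\la,L^2]$,
\begin{equation}\label{eq:pot}
\int_0^Tp^\om_{s,s+t}(z,z)\,\md t=(1+o(1))\,\sigma^2.
\end{equation}
Indeed, times $t\le L^\delta$ contribute at most $C(1+\delta\la)$ by \eqref{eq:GB}. By \eqref{eq:llt}, the remaining times contribute $(4\pi\ka)^{-1}\ln(T/L^\delta)+O(1)$. The same proof gives \eqref{eq:pot} for the reversed environment.

\smallskip
\emph{Step 2.} Let $y\in D$ be at distance at least $r_0$ from $A\setminus\{y\}$. Every $y\in A'$ has this property. We claim that, for $t\le2L^2$,
\begin{equation}\label{eq:occ}
\sum_{z\in A'\setminus\{y\}}\int_0^tp^\om_{s,s+u}(y,z)\,\md u\le C\rho\,(t+b^2\ln\la).
\end{equation}
Each block contains at most $2\rho b^2$ points of $A'$. For $u\ge b^2$, \eqref{eq:GB} thus bounds the sum over $z$ by $C\rho$. The integral over $u\le b^2$ is at most $C\me^{-c|y-z|/b}\ln\la$ for each $z$, since $|y-z|\ge r_0$. This proves \eqref{eq:occ}.

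Suppose moreover that $y\in B(x_0,\ell/4)$ and that $t/L^2$ is bounded below. Then the left-hand side of \eqref{eq:occ} equals $(1+o(1))\rho t$. To see this, fix $\eta>0$. For $u\ge\eta L^2$, \eqref{eq:llt} and \eqref{eq:GB} allow us to replace $p^\om$ by $\bar p$ at the cost of an error $o(\rho)$ in the sum over $z$. This sum is then $(1+o(1))\rho$, because $b=o(L)$ and good blocks contain $(1+o(1))\rho b^2$ pins. By \eqref{eq:occ}, the times $u\le\eta L^2$ are negligible as $\eta\downarrow0$.

\smallskip
\emph{Step 3.} For $t\le L^2$, let $h(y,z)$ be the probability that the walk from $(s,y)$ hits $z\in A'$ by time $s+t$. The strong Markov property at the hitting time and \eqref{eq:pot} give
\[
(1-o(1))\int_0^tp^\om_{s,s+u}(y,z)\,\md u\le\sigma^2h(y,z)\le(1+o(1))\int_0^{t+L^2/\la}p^\om_{s,s+u}(y,z)\,\md u.
\]
Recall that $\rho/\sigma^2=\ka/L^2$. By \eqref{eq:occ},
\begin{equation}\label{eq:hit}
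\sum_{z\in A'\setminus\{y\}}h(y,z)\le C\big(tL^{-2}+\la^{-1/6}\big).
\end{equation}
This bound uses only \eqref{eq:GB} and \eqref{eq:pot}, so it also holds for the reversed walk. From $B(x_0,\ell/4)$, either walk leaves $D$ within time $t$ with probability at most $C\me^{-c\ell/\sqrt{1+t}}$. Now (ii) follows from \eqref{eq:loop}.

Next let $t=\alpha L^2$, with $\alpha$ in a compact subset of $(0,1]$. Let $y\in B(x_0,\ell/4)$ satisfy $d(y)\ge r_0$. By Step 2, $\sum_zh(y,z)=\ka\alpha+o(1)$. Applying \eqref{eq:hit} twice, the expected number of pairs of distinct points of $A'$ that are both hit is at most $C\alpha^2+o(1)$. Bonferroni's inequality yields
\begin{equation}\label{eq:kill}
\rP^\om_{s,y}\big[X\text{ leaves $U$ by time }s+\alpha L^2\big]=\ka\alpha+O(\alpha^2)+o(1).
\end{equation}

\smallskip
\emph{Step 4.} Consider functions $f$ with $|f|\le1$ and Lipschitz constant at most $1/L$. This class is preserved by $k_t$. By H\"older's inequality, \eqref{eq:GB} and \eqref{eq:kill}, the expectation of $|f(X_{s+\alpha L^2})-f(y)|$ on the event in \eqref{eq:kill} is at most $C\alpha^{1/2}\alpha^{3/4}+o(1)$. With \eqref{eq:llt} and \eqref{eq:GB} for the unkilled walk, we obtain
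\[
\Big|\sum_z\big(p^{\om,U}_{s,s+\alpha L^2}-k_{\alpha L^2}\big)(y,z)f(z)\Big|\le C\alpha^{5/4}+o(1)
\]
for $y$ as in \eqref{eq:kill}.

Split $[0,t]$, where $t\in[L^2/(2K),KL^2]$, into $n\ge K$ equal intervals. At each intermediate time, by \eqref{eq:GB}, the walk is in $B(x_0,\ell/4)\cap\{d\ge r_0\}$ with probability $1-o(1)$. Iterating the last estimate gives a total error $C_Kn^{-1/4}+o(1)$. As $n$ is arbitrary,
\begin{equation}\label{eq:weak}
\sum_z\big(p^{\om,U}_{0,t}-k_t\big)(y,z)f(z)=o(1)\qquad\text{if }d(y)\ge r_0.
\end{equation}
For arbitrary $y\in B(x_0,KL)$ and $f\ge0$, we ignore the killing during the first interval. This gives \eqref{eq:weak} with $\le$ in place of $=$.

\smallskip
\emph{Step 5.} Let $\alpha\le1/(2K)$ and $t'=t-\alpha L^2$. Write
\[
p^{\om,U}_{0,t}(y,z)=\sum_xp^{\om,U}_{0,t'}(y,x)\,p^{\om,U}_{t',t}(x,z).
\]
Removing the killing from the last factor increases the sum. If $d(z)\ge r_0$, the increase is at most $CKL^{-2}(\alpha+o(1))$, by \eqref{eq:GB} and by \eqref{eq:hit} for the reversed walk. By \eqref{eq:llt} and \eqref{eq:GB}, the unkilled factor is $\bar p_{\alpha L^2}(x,z)+o(L^{-2})$, uniformly in $x$. We apply Step 4 to a constant multiple of $L^2\bar p_{\alpha L^2}(\cdot,z)$ and then let $\alpha\downarrow0$. This proves (i).
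\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}-(ii) and (iii)}
We take $M\equiv1$.

\smallskip
\emph{Step 1.} Suppose that $0$ is deep, and fix $K$ and $T\ge2$. Let $y\in B(0,KL)$. By Proposition~\ref{prop:killed}-(i) and \eqref{eq:GB}, the walk from $y$ survives until time $TL^2/2$ with annealed probability at most $\me^{-\ka T/2}+o(1)$. By \eqref{eq:regular}, Lemma~\ref{lem:tail} applies with $\Theta=C$ to a square of side $\asymp L$ made of good blocks. Since $\me^{-t\cH}$ is positive semidefinite, the Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:tailD}
\int_{2TL^2}^\infty\E p^{\om,U}_{0,t}(y,z)\,\md t\le C\me^{-cT}+o(1),\qquad y,z\in B(0,KL).
\end{equation}

\smallskip
\emph{Step 2.} Suppose also that $d(0)\ge r_0$, and fix $\alpha\in(0,1)$. With all kernels evaluated at $(0,0)$,
\begin{align*}
\mu_U[\phi(0)^2]-\int_0^\infty k_t\,\md t={}&\int_0^{\alpha L^2}(\E p^\om_{0,t}-\bar p_t)\,\md t+\int_0^{\alpha L^2}\E\big[p^{\om,U}_{0,t}-p^\om_{0,t}\big]\,\md t\\
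&+\int_0^{\alpha L^2}(\bar p_t-k_t)\,\md t+\int_{\alpha L^2}^\infty(\E p^{\om,U}_{0,t}-k_t)\,\md t.
\end{align*}
By Lemma~\ref{lem:short} and Theorem~\ref{thm:llt} with $r=\ell$, the first term tends to the finite constant $\int_0^\infty(j(t)-\bar p_t)\,\md t$. In the second term, times $t\le r_0^2/\la$ contribute $o(1)$ by \eqref{eq:loop} and \eqref{eq:exit}. Later times contribute $O(\alpha+\la^{-1/6}\ln\la)$ by Proposition~\ref{prop:killed}-(ii). The third term is $O(\alpha)$. The fourth is $o(1)$ by Proposition~\ref{prop:killed}-(i) and \eqref{eq:tailD}.

Since $\bar p_t(0,0)=(4\pi\ka t)^{-1}+O(t^{-2})$, the difference $\int_0^\infty k_t\,\md t-\bar g\la$ converges. Letting $\alpha\downarrow0$, we find a constant $c'_V$ such that
\begin{equation}\label{eq:varA}
\mu_U[\phi(0)^2]=\bar g\la+c'_V+o(1).
\end{equation}
Similarly, let $z=\lfloor Lx\rfloor$ with $x$ in a compact subset of $\R^2\setminus\{0\}$, and suppose that $d(z)\ge r_0$. Short times are now controlled by \eqref{eq:GB}, and we get
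\begin{equation}\label{eq:covA}
\mu_U[\phi(0)\phi(z)]=\int_0^\infty\frac{\me^{-\ka t-|x|^2/(4\ka t)}}{4\pi\ka t}\,\md t+o(1)=\bar gK_0(|x|)+o(1).
\end{equation}

\smallskip
\emph{Step 3.} We average over $A$. On $\cR_0$, Lemma~\ref{lem:site} gives $|\mu_U[\phi(0)^2]-\bar g\la|\le C\la^{1/5}$. By \eqref{eq:deep}, the part of $\cR_0$ on which $0$ is not deep thus contributes an error $O(\la^{-1/10}\ln\la)$. By \eqref{eq:BL} and \eqref{eq:dtail}, $\mu_U[\phi(0)^2]$ has norm at most $C\la$ in $L^2(\nu)$. Hence $\cR_0^c$ contributes $O(\la\cdot\la^{-5/4})$. So \eqref{eq:varA} holds under $\mu^\ve_\Lambda$, and inserting \eqref{eq:scales} proves (ii).

On $\cR_0\cap\cR_z$ we have $\mu_U[\phi(0)\phi(z)]\le C\la^{1/5}$, by \eqref{eq:GB}, \eqref{eq:tailR} and the Cauchy-Schwarz inequality. The same argument therefore transfers \eqref{eq:covA} to $\mu^\ve_\Lambda$.

\smallskip
\emph{Step 4.} Let $h=L^{-2}f(\cdot/L)$ with $f\ne0$, and suppose that $0$ is deep. Times $t\le\alpha L^2$ contribute at most $\alpha L^2\|h\|^2\le C_f\alpha$ to $\Gamma_h$. Only $o(L^2)$ sites in the support of $h$ have $d<r_0$. Proposition~\ref{prop:killed}-(i) and \eqref{eq:tailD} thus show that $\Gamma_h$ converges in $L^1$ to $\ka^{-1}\langle f,(1-\Delta)^{-1}f\rangle$, uniformly in $A$. The Gaussian limit follows from \eqref{eq:Stein} and \eqref{eq:deep}. \qed

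\section{Asymptotics of the mass}\label{sec:mass}

Theorem~\ref{thm:mass} states that $Lm^\pm(\ve)\to1$. We prove the two inequalities separately.

\subsection{Proof of Theorem~\ref{thm:mass}: upper bound}
Fix a large $K$. For $|x|$ large, let $n=\lceil|x|/(KL)\rceil$, and let $y_j$ be a lattice point nearest to $jx/n$, for $0\le j\le n$. Let $\mathcal T$ be the event that all $y_j$ are deep and that $d(0),d(x)\ge r_0$.

This event concerns a connected family of at most $Cn\la^{1/5}\ln\la$ blocks. Reveal them in such an order that each block after the first is adjacent to an earlier one. Good blocks are not empty. So, as long as all earlier blocks are good, Lemma~\ref{lem:good} shows that the next one meets the requirements with conditional probability at least $1-C\la^{-1/2}$. For the first block we use \eqref{eq:peierls}. Hence $\nu[\mathcal T]\ge\me^{-n}$ for small $\ve$.

Fix $A\in\mathcal T$ and take $M\equiv1$. The sets $D_j=B(y_j,L)\cap\{d\ge r_0\}$ have at least $L^2$ points. Let $t_*=KL^2/(2\ka)$ and $t\in[t_*,t_*+1]$, and put
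\[
Y_j:=\min_{y\in D_j,\,z\in D_{j+1}}L^2\,p^{\om,U}_{jt,(j+1)t}(y,z).
\]
We use Proposition~\ref{prop:killed}-(i), with a larger value of its parameter, and the local limit theorem for $\bar p$. They show that, with probability at least $1-L^{-10}$,
\[
Y_j\ge\frac cK\exp\Big(-\frac K2-\frac{(K+3)^2}{2K}\Big)\ge\frac cK\,\me^{-K}.
\]
Moreover, $y$ and $z$ are joined in $U$ by a lattice path of length $k\le CKL$, because the pins are isolated. The walk follows this path with probability at least $\me^{-4c_+t}(c_-t)^k/k!$. So $Y_j\ge\me^{-CKL^2}$ always, and thus $\E\ln Y_j\ge-K-\ln K-C$ for small $\ve$.

Since $p^{\om,U}_{0,nt}(0,x)\ge L^{-2}\prod_{j<n}Y_j$, Jensen's inequality and integration over $t$ give
\[
\mu^\ve_\Lambda[\phi(0)\phi(x)]\ge L^{-2}\,\me^{-n(K+\ln K+C)}.
\]
Here we also used that the covariance is non-negative for every $A$. Hence $\limsup_{\ve\downarrow0}Lm^+(\ve)\le1+(\ln K+C)/K$, and we let $K\to\infty$. \qed

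\subsection{Proof of Theorem~\ref{thm:mass}: lower bound}
We must rule out that correlations travel more cheaply through rare regions. There are two kinds: regions where the pins are atypical, and regions where the environment is atypical. We treat the first by a first-passage estimate, and the second by a logarithmic Sobolev inequality. Large regions without pins would ruin that inequality, so we accelerate the dynamics in them.

Fix $A$ with $0\in U$. Let $M=1$ on good blocks and $M=M_*$ elsewhere. By \eqref{eq:regular}, if $M_*=M_*(\Lambda)$ is large enough, then
\[
\sum_xM_x^{-1}f(x)^2\le2C_0L^2\|\nabla f\|^2\qquad\text{for all $f$ vanishing off $U$}.
\]
In the variables $\phi(x)/\sqrt{M_x}$, the Hessian of the Hamiltonian is thus at least $cL^{-2}$. The Bakry-\'Emery criterion \cite{BE85} gives, uniformly in $A$ and $\Lambda$,
\begin{equation}\label{eq:LSI}
\mathrm{Ent}_{\mu_U}(F^2)\le CL^2\,\cD(F,F).
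\end{equation}
Let $u$ be the solution in \eqref{eq:HS1} for this mobility, and define its energy density
\[
\fe(x):=M_x^{-1}\cD(u_x,u_x)+\frac12\sum_{e\ni x}\mu_U\big[V''(\nabla\phi(e))\,\nabla u(e)^2\big].
\]
Fix $K\ge5$. We call $x_0$ \emph{active} if it is deep and $|x_0|\ge2KL$.

\begin{lemma}\label{lem:decay}
If $\ve$ is small, depending on $K$, then every active site $x_0$ satisfies
\[
\sum_{x\in B(x_0,L)}\mu_U[u_x^2]\le CK^4\me^{-2K}L^2\sum_{x\in B(x_0,(K+4)L)}\fe(x).
\]
\end{lemma}

\begin{proof}
Write $\mathfrak E$ for the last sum and $B_k=B(x_0,kL)$. Let $D=B_{K+3}\setminus B_{K-2}$ and $T=KL^2/\ka$. By \eqref{eq:regular},
\begin{equation}\label{eq:uL2}
\sum_{x\in B_{K+3}}\mu_U[u_x^2]\le CL^2\,\mathfrak E.
\end{equation}

\smallskip
\emph{Step 1.} With probability at least $1-L^{-10}$, for all $y\in B_1$,
\begin{equation}\label{eq:point}
p^{\om,U}_{0,t}(y,z)\le CL^{-2}\me^{-K}\quad\text{if }z\in D,\ t\le T,\text{ or if }z\in B_{K+3},\ t=T.
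\end{equation}
For $t\le\alpha L^2$, with $\alpha$ a small constant, this follows from \eqref{eq:GB}. For larger $t$ it follows from Proposition~\ref{prop:killed}-(i), the local limit theorem for $\bar p$, and the inequality
\[
\frac{\ka t}{L^2}+\frac{|y-z|^2}{4\ka t}\ge\frac{|y-z|}L.
\]
Let $\Omega_0$ be the set of initial configurations $\phi_0$ given which \eqref{eq:point} fails with probability at most $L^{-5}$. Then $\mu_U[\Omega_0^c]\le L^{-5}$. The entropy inequality, applied to $5\la\mathbf 1_{\Omega_0^c}$, gives
\[
5\la\,\mu_U[u_x^2;\Omega_0^c]\le\mathrm{Ent}_{\mu_U}(u_x^2)+\mu_U[u_x^2]\ln2.
\]
By \eqref{eq:LSI} and \eqref{eq:uL2},
\begin{equation}\label{eq:rare}
\sum_{x\in B_1}\mu_U[u_x^2;\Omega_0^c]\le C\la^{-1}L^2\,\mathfrak E.
\end{equation}

\smallskip
\emph{Step 2.} Define
\[
w^2:=\sum_{x\in B_1}\mu_U[u_x^2;\Omega_0],\qquad v_t(z):=\mathbf 1_{\Omega_0}(\phi_0)\sum_{y\in B_1}u_y(\phi_0)\,p^{\om,U}_{0,t}(y,z).
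\]
Where \eqref{eq:point} applies, $|v_t(z)|\le CL^{-1}\me^{-K}\|v_0\|$. In any case $\|v_t\|\le\|v_0\|$. By the definition of $\Omega_0$, for $t\le T$ and small $\ve$,
\begin{equation}\label{eq:v}
\E\sum_{z\in D}v_t(z)^2+\E\sum_{z\in B_{K+3}}v_T(z)^2\le CK^2\me^{-2K}w^2.
\end{equation}
Let $\chi$ be a cut-off function with $\mathbf 1_{B_K}\le\chi\le\mathbf 1_{B_{K+1}}$ and $|\nabla\chi|\le C/L$. As $v_0$ vanishes on $D$, the parabolic Caccioppoli inequality and \eqref{eq:v} give
\begin{equation}\label{eq:gradv}
\E\int_0^T\sum_{e:\,\nabla\chi(e)\ne0}\nabla v_t(e)^2\,\md t\le\frac C{L^2}\,\E\int_0^T\sum_{z\in D}v_t(z)^2\,\md t\le CK^3\me^{-2K}w^2.
\end{equation}

\smallskip
\emph{Step 3.} Let $x\in U\cap B_{K+1}$, so that $M_x=1$ and $x\ne0$. By \eqref{eq:HS1}, $u_x$ lies in the domain of the generator of $(\phi_t)$, and
\[
u_x(\phi_t)+\int_0^t\big(\cL^\om_su(\phi_s)\big)(x)\,\md s
\]
is a square-integrable martingale. The process $v$ is adapted and solves $\partial_tv=\cL^\om_tv$ on $U$. We apply the product rule to $\langle v_t,\chi u(\phi_t)\rangle$ and sum by parts:
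\[
w^2=\E\langle v_T,\chi u(\phi_T)\rangle-\E\int_0^T\sum_e\om_t\,\nabla\chi\,\big(\bar v_t\,\nabla u(\phi_t)-\bar u(\phi_t)\,\nabla v_t\big)\,\md t.
\]
Here a bar denotes the average over the two endpoints of an edge. By stationarity, the Cauchy-Schwarz inequality, \eqref{eq:uL2}, \eqref{eq:v} and \eqref{eq:gradv}, the right-hand side is at most $CK^2\me^{-K}wL\sqrt{\mathfrak E}$. So $w^2\le CK^4\me^{-2K}L^2\mathfrak E$. Adding \eqref{eq:rare} completes the proof.
\end{proof}

\begin{proof}[Proof of the lower bound]
Fix $\delta\in(0,1)$. Let $\cN\subset\R^2$ be the union of the closed unit discs around the sites that are not active. Let $\mathbf d(x)$ be the infimum, over polygonal paths from $0$ to $x$, of the length of the path outside $\cN$. Set
\[
\psi(x):=\exp\big((1-\delta)\,\mathbf d(x)/L\big).
\]
The function $\mathbf d$ is $1$-Lipschitz, and $\nabla\psi(e)=0$ unless both endpoints of $e$ are active.

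\smallskip
\emph{Step 1.} Testing \eqref{eq:HS1} with $\psi^2u$ and using Young's inequality, we get
\[
\frac12\sum_x\psi(x)^2\fe(x)\le\mu_U[\phi(0)^2]+\frac C{L^2}\sum_{x\text{ active}}\psi(x)^2\mu_U[u_x^2].
\]
Cover the active sites by balls of radius $L$ around a maximal $L$-separated set of active sites, and apply Lemma~\ref{lem:decay} to each ball. The enlarged balls overlap at most $CK^2$ times. The last term is therefore at most
\[
CK^6\me^{-2K}\me^{2(1-\delta)(K+5)}\sum_x\psi(x)^2\fe(x).
\]
We fix $K=K(\delta)$ so that the prefactor is at most $\frac14$. Then $\sum_x\psi(x)^2\fe(x)\le4\mu_U[\phi(0)^2]$.

Now write $u_x$ as a sum of gradients along a lattice path of length at most $2d(x)$ from $x$ to $U^c$. By \eqref{eq:HS1} and \eqref{eq:BL},
\[
\mu_U[\phi(0)\phi(x)]\le C\,d(x)\,\me^{2d(x)/L}\sqrt{\ln(1+d(0))}\;\psi(x)^{-1}.
\]
This is trivially true if $0\in A$ as well. By \eqref{eq:dtail} and the Cauchy-Schwarz inequality,
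\begin{equation}\label{eq:agmon}
\mu^\ve_\Lambda[\phi(0)\phi(x)]\le C_\ve\,\nu\big[\psi(x)^{-2}\big]^{1/2}.
\end{equation}

\smallskip
\emph{Step 2.} We claim that, for small $\ve$, large $|x|$ and $\Lambda\supset B(0,2|x|)$,
\begin{equation}\label{eq:fpp}
\nu\big[\mathbf d(x)<(1-\delta)|x|\big]\le\me^{-2|x|/L}.
\end{equation}
Take a path from $0$ to $x$ whose length outside $\cN$ is less than $(1-\delta)|x|$, and let $n=\lfloor|x|/\ell\rfloor$. Put $x_0=0$, and for $i<n$ let $x_{i+1}$ be the last point of the path at distance $\ell$ from $x_i$. These points are at mutual distance at least $\ell$.

If the disc of radius $\ell$ around $x_i$ avoids $\cN$, then the piece of the path from $x_i$ to $x_{i+1}$ has length at least $\ell$ outside $\cN$. So at least $\delta n-1$ of the discs meet $\cN$. For each of them, either $|x_i|\le3\ell$ or a bad block lies within distance $3\ell$ of $x_i$. By the separation of the $x_i$, there are at least $k:=\lceil c\delta n\rceil$ distinct bad blocks within distance $3\ell$ of these points.

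Record only the cells of the grid $\ell\Z^2$ that contain the $x_i$. There are at most $C^n$ such records, and each leaves at most $Cn\la^{1/5}\ln\la$ candidates for the bad blocks. By \eqref{eq:peierls}, the probability in \eqref{eq:fpp} is at most
\[
C^n\big(C_\delta\la^{1/5}\ln\la\big)^k\big(C\la^{-1/4}\big)^k\le\exp(-c\delta n\ln\la)\le\exp\big(-c\delta\sqrt{\ln\la}\,|x|/L\big).
\]
This proves \eqref{eq:fpp}.

\smallskip
\emph{Step 3.} By \eqref{eq:agmon} and \eqref{eq:fpp}, for small $\ve$ and large $|x|$,
\[
\mu^\ve[\phi(0)\phi(x)]\le C_\ve\,\me^{-(1-\delta)^2|x|/L}.
\]
Thus $\liminf_{\ve\downarrow0}Lm^-(\ve)\ge(1-\delta)^2$. Letting $\delta\downarrow0$ completes the proof of Theorem~\ref{thm:mass}.
\end{proof}

\end{document}
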